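\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\dH{\dim_{\mathcal{H}}}
\def\ex{\operatorname{ex}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Hausdorff dimension of pinned distance sets and perpendicular bisectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact set $E\subset\R^2$ with $\dH(E)>1.185$ contains a point $x$ whose pinned distance set
$$\Delta_x(E)=\{|x-y|:y\in E\}$$
has Hausdorff dimension $1$. This lowers the threshold $\frac54$ of Guth--Iosevich--Ou--Wang and Liu. Assuming only $\dH(E)>1$, we show that $\dH(\Delta_x(E))=1$ for all $x\in\R^2$ outside a set of dimension less than $1.567$.
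\end{abstract}
\maketitle

\section{Introduction}

\subsection{Distances and pinned distances}
Falconer conjectured that a compact set $E\subset\R^d$ with $\dH(E)>\frac d2$ determines a set of distances of positive measure. A proof was recently given in \cite{OAF}; see also \cite{BIY,ILLLR}. The pinned problem, in which one endpoint $x$ is fixed, is still open in the plane. One expects that $\dH(E)>1$ forces $\dH(\Delta_x(E))=1$, and even $|\Delta_x(E)|>0$, for some $x\in E$.

\subsection{Known bounds in the plane}
Guth, Iosevich, Ou and Wang \cite{GIOW} proved the pinned statement for $\dH(E)>\frac54$. Building on their estimates, Liu \cite{Liu} showed that if $s=\dH(E)>1$ and $0<\tau<1$, then
\begin{equation}\label{Liu}
\dH\{x\in\R^2:\dH(\Delta_x(E))<\tau\}\leq\max\{2+3\tau-3s,\ 2-s\}.
\end{equation}
Hence $\sup_{x\in E}\dH(\Delta_x(E))\geq\min\{\frac43s-\frac23,1\}$.

For $s$ near $1$, multiscale arguments going back to Keleti and Shmerkin \cite{KS} do better. After work of Shmerkin \cite{Shm}, Stull \cite{Stu} and Fiedler--Stull \cite{FS}, Iosevich and Yavicoli \cite{IY} obtained the lower bound $0.7813\ldots$, with refinements depending on $s$. None of these bounds reaches $1$ for any $s<\frac54$. Smaller thresholds have been obtained under assumptions on packing dimension; see \cite{FS,GLW} and the references there.

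\subsection{Main results}
Below, $e$ is the base of the natural logarithm.

\begin{thm}\label{main}
Let $E\subset\R^2$ be compact, $s=\dH(E)>1$, and $0<\tau\leq1$. Then
$$\dH\{x\in\R^2:\dH(\Delta_x(E))<\tau\}\leq\max\left\{1,\ \Phi(s)-\tfrac52(1-\tau)\right\},$$
where
$$\Phi(s)=2-\frac1e-\Big(3-\frac2e\Big)(s-1)-\frac1{2e+1}\min\Big\{s-1,\frac{3-2s}e\Big\}.$$
In particular, some $x\in E$ satisfies $\dH(\Delta_x(E))=1$ as soon as
$$s>s_0:=1+\frac{1-\frac1e}{4-\frac2e+\frac1{2e+1}}=1.18485\ldots$$
For $1<s\leq s_0$ we have $\sup_{x\in E}\dH(\Delta_x(E))\geq1-\frac{11}8(s_0-s)$.
\end{thm}

This improves \eqref{Liu} whenever the right side of \eqref{Liu} exceeds $1$. The lower bound for pins in $E$ improves Liu's for all $1<s<\frac54$, and improves all the general bounds quoted above for $1.05\leq s<\frac54$.

As $s,\tau\to1$, the estimate \eqref{Liu} becomes trivial. In that regime a second argument gives more than Theorem \ref{main}.

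\begin{thm}\label{second}
If $E\subset\R^2$ is compact and $\dH(E)>1$, then
$$\dH\{x\in\R^2:\dH(\Delta_x(E))<1\}\leq\frac74-\frac1{2e}=1.56606\ldots$$
\end{thm}

\begin{remark}
Both theorems extend to Borel sets by passing to compact subsets. They do not reach the conjectured threshold $1$, and they do not give positive measure. The deep results used for Theorem \ref{main} are Orponen's radial projection theorem \cite{Orp} and the two-ends Furstenberg estimate of Wang and Wu \cite{WW}, which rests on \cite{RW}. Theorem \ref{second} also uses the Kakeya theorem of Wang and Zahl \cite{WZ} and the Kakeya maximal estimate in $\R^3$ from the preprint \cite{OAK}.
\end{remark}

\subsection{Perpendicular bisectors}
If a pin has few distances, then the circles around it contain many points of $E$. The bisector of two nearby points on such a circle passes through too many pins, so there are few bisectors. On the other hand, the direction of the bisector is the average of the polar angles of the two points, and these averages cannot take too few values. In discrete geometry this scheme is due to Solymosi and T\'oth \cite{ST}, and was sharpened by Tardos \cite{Tar} and Katz--Tardos \cite{KT}. For fractal sets, bisectors appear in \cite{Stu,FS}, and they are combined with the Katz--Tardos bound and Furstenberg estimates in \cite{IY}.

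Section \ref{setup} carries out this scheme for arbitrary Frostman measures. We then add two arguments. For Theorem \ref{main}, we fix a bisector and project the points of $E$ that produce it from the pins lying on it. A second Furstenberg estimate shows that a pair of polar angles carries more entropy than one angle, which strengthens Tardos's inequality. For Theorem \ref{second}, we compose the reflections in two bisectors. In the coordinates of Elekes and Sharir \cite{ES}, the resulting rotations form a Kakeya-type set in $\R^3$.

\medskip
{\bf Notation.} We write $a_+=\max\{a,0\}$, and $A\lesssim B$ if $A\leq CB$ with $C$ independent of the scale $\delta$. The symbol $o(1)$ refers to $\delta\to0$.

\section{Review of entropy and incidence estimates}\label{review}

\subsection{Entropy}
All random variables depend on a parameter $\delta$, which tends to $0$ along a sequence. Random points, numbers and lines lie within distance $\delta^{-o(1)}$ of the origin. A line is identified with its angle and its signed distance to the origin. For such an object $U$, let $U_t$ be the grid cell of side $\delta^t$ that contains it.

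Call a discrete variable $U$ \emph{uniform}, with \emph{entropy} $H(U)=h$, if it takes at most $\delta^{-h-o(1)}$ values, each with probability at most $\delta^{h-o(1)}$. A \emph{refinement} consists in passing to a subsequence and conditioning on an event of probability $\delta^{o(1)}$. A uniform variable stays uniform under refinement, with the same entropy.

A variable with $\delta^{-O(1)}$ values becomes uniform after a refinement: sort the values by the size of their probabilities and keep one class. A diagonal argument handles countably many variables. We always refine so that all finite tuples of the variables under discussion are uniform; it suffices to treat rational scales. We also arrange that every distance or angle under discussion is $\delta^{r+o(1)}$ for some $r\in[0,\infty]$.

Now $H$ is the limit of Shannon entropy divided by $\log\frac1\delta$. Thus $H(\cdot|\cdot)$ and the mutual information $I(\cdot\,;\cdot|\cdot)$ obey the usual rules. We say that $V$ \emph{determines} $U$ if $H(U|V)=0$, for example if $V$ leaves only $\delta^{-o(1)}$ possibilities for $U$. We use two more facts throughout.
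\begin{itemize}
\item If $U,U'$ are conditionally independent given $V$, then $I(U;U'|V)=0$ after any refinement. Indeed, a refinement costs only $o(\log\frac1\delta)$ in relative entropy.
\item By Markov's inequality, for a \emph{typical} value of $V$, meaning outside an event of probability $o(1)$, the conditional law of $U$ is uniform with entropy $H(U|V)$. So the lemmas of this section hold with all entropies conditioned on a further variable $V$, in coordinates that may depend on $V$.
\end{itemize}

\subsection{Points and lines}
In the next two lemmas, $Z$ is a random point of $\R^2$ and $L$ is a random line with $\operatorname{dist}(Z,L)\leq\delta^{w-o(1)}$. For $0\leq s\leq w$ put
$$\ex(s)=s-I(Z_s;L_s),\qquad q(s)=H(L_s|Z_w).$$
Thus $\ex$ measures the excess of incidences, and $q$ is the entropy of the direction of $L$ given the point. All maxima are over $s\in[0,w]$. The first lemma is the standard high-low estimate; compare \cite{GSW}.

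\begin{lem}\label{highlow}
We have
\begin{align}
2\ex(w)&\leq\max_s\big(3s-H(Z_s)-H(L_s)\big),\label{hl1}\\
\ex(w)&\leq\max_s\big(2s-H(Z_s)-q(s)\big).\label{hl2}
\end{align}
\end{lem}

\begin{proof}
After a rotation and a refinement, write $L$ as $z_2=l_0+l_1z_1$ with $|l_1|\leq1$. Let $\mu,\lambda$ be the laws of $Z$ and $(l_0,l_1)$. Counting the values of $(Z_w,L_w)$ shows that the $\delta^{w-o(1)}$-incident pairs have $\mu\times\lambda$-measure at least $\delta^{I(Z_w;L_w)+o(1)}$. So an approximate identity of that width, evaluated at $z_2-l_0-l_1z_1$, has integral at least $\delta^{-\ex(w)+o(1)}$.

Split the approximate identity into Littlewood--Paley pieces. By Plancherel, the piece at frequency $R=\delta^{-s}$ defines an operator of local $L^2$ norm $\lesssim R^{-1/2}$. Its kernel has frequency at most $\delta^{-o(1)}R$ in all four variables, so $\mu,\lambda$ may be mollified at the corresponding scale. The mollified measures have $L^2$ norms at most $R\,\delta^{H(Z_s)/2-o(1)}$ and $R\,\delta^{H(L_s)/2-o(1)}$. This gives \eqref{hl1}.

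For \eqref{hl2}, apply \eqref{hl1} at a scale where $\ex$ is largest, and use $H(L_s)\geq q(s)+s-\max\ex$.
\end{proof}

\begin{lem}\label{furst}
Let $0<t<2$ and $t^*=\min\{t,2-t\}$. If $q(s)>0$ for all $s\in(0,w]$, then
$$I(Z_w;L_w)\geq\min\{t,1\}\,w-\max_s\big(ts-H(Z_s)\big)-\frac12\max_s\big(t^*s-q(s)\big).$$
\end{lem}

\begin{proof}
The main theorem of \cite{WW} has the following dual form. Let $\mathcal P$ be a set of points in the unit disc with $\lesssim(h/r)^t$ points in each disc of radius $h\geq r$. Through each point take $M$ lines with $r$-separated directions. Assume that every arc of length $h\geq r$ contains at most $\Gamma(h/r)^{t^*}$ of these directions, and that every arc of length $r^{\epsilon_1}$ contains $\lesssim r^{\epsilon_2}M$ of them, where $0<\epsilon_2<\epsilon_1$. Then, for every $\epsilon>0$, the $r$-covering number of the set of all these lines is
$$\gtrsim r^{\epsilon+t\epsilon_1/2}\,(Mr^t/\Gamma)^{1/2}\,M\,\#\mathcal P.$$

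Take $r=\delta^w$ and $\omega=\max_s(ts-H(Z_s))$. We may assume $\omega<tw$. A typical value of $Z_w$ carries $M=\delta^{-q(w)+o(1)}$ typical directions, of which at most $\delta^{q(s)-o(1)}M$ lie in any arc of length $\delta^s$. So we may take
$$\Gamma=\delta^{-\max_s(q(w)-q(s)-t^*(w-s))-o(1)},$$
and every $\epsilon_1>0$ is allowed because $q>0$.

A disc of radius $\delta^s$ has probability at most $\delta^{ts-\omega-o(1)}$. Random sampling of the typical values of $Z_w$ therefore gives an admissible $\mathcal P$ with $\delta^{-tw+\omega+\epsilon}$ points. Substitute these values, let $\epsilon,\epsilon_1\to0$, and use $I(Z_w;L_w)=H(L_w)-q(w)$.
\end{proof}

The next lemma is needed only for Theorem \ref{second}. By a \emph{$(t_1,t_2)$-prism} we mean a box of dimensions $\delta^{t_1}\times\delta^{t_2}\times1$, up to factors $\delta^{o(1)}$, taken from a fixed sufficiently fine net.

\begin{lem}\label{kakeya}
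Let $\Lambda=\{(p_0+\zeta p_1,\zeta):|\zeta|\leq\delta^{-o(1)}\}$ be a random segment in $\R^3$, and let $G$ be a random point on it. Suppose that, on any refinement, every random $(t_1,t_2)$-prism $\Pi\supset\Lambda$ with $0\leq t_2\leq t_1\leq w$ satisfies $H(\Pi)\geq t_1+t_2-\omega$. Then
$$H(G_w)\geq3H(G_w|\Lambda_w)-\omega.$$
\end{lem}

\begin{proof}
We use two theorems about a family $\mathbb T$ of $r$-tubes in $\R^3$.
\begin{itemize}
\item (\cite{WZ}; see also \cite{GWZ}.) If every box $\Pi$ contains at most $r^{-2-o(1)}|\Pi|$ of the tubes, then their union has volume at least $r^{2+o(1)}\#\mathbb T$.
\item (\cite{OAK}.) The Kakeya maximal operator has norm $r^{-o(1)}$ from $L^3(\R^3)$ to $L^3(S^2)$. Hence, if the directions are $r$-separated, a set containing a proportion $\lambda$ of each tube has volume at least $\lambda^3r^{2+o(1)}\#\mathbb T$.
\end{itemize}

Put $r=\delta^w$ and $q=H(G_w|\Lambda_w)$. We may assume $\omega<2w$, since otherwise $H(G_w)\geq q$ suffices. Rescaling by $\delta^{o(1)}$, we may assume that $G$ lies in $|\zeta|\leq1$ and that $\Lambda$ extends to $|\zeta|\leq3$. Keep only values of $\Lambda_w$ that carry $\delta^{-q+o(1)}$ values of $G_w$.

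Fix $\epsilon>0$. As long as some $(t_1,t_2)$-prism contains segments of total probability at least $\delta^{t_1+t_2-\omega-\epsilon}$, remove these segments. This removes less than half of the mass. Otherwise, pigeonholing $t_1,t_2$ would give a random prism that violates the hypothesis. A random sample $\mathbb T$ of $r^{-2}\delta^{\omega+\epsilon}$ of the remaining segments satisfies the assumption of the first theorem.

Apply that theorem in the slab $2\leq\zeta\leq3$. By Fubini, there is a plane $\zeta=\zeta_0$ in this slab which $\delta^{o(1)}\#\mathbb T$ of the segments meet in $r$-separated points. The projective map $(p,\zeta)\mapsto(p,1)/(\zeta-\zeta_0)$ sends them to lines with $r$-separated directions, and it is bi-Lipschitz on the region containing $G$. The second theorem, with $\lambda=r\delta^{-q+o(1)}$, gives $H(G_w)\geq3q-\omega-\epsilon$.
\end{proof}

\subsection{Tardos's inequality}
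The following is a conditional version of the inequality in \cite{Tar}, and the proof follows the method of that paper.

\begin{lem}\label{tardos}
For every $\alpha<\frac1e$ there is an integer $m$ with the following property. Let $\phi^1,\dots,\phi^m$ be random numbers and let $0\leq r\leq t$. Suppose that each of $H(\phi^i_r)$, $H(\phi^i_t,\phi^k_t)$ and $H((\phi^i+\phi^k)_t,\phi^i_r)$ is independent of the choice of $i\neq k$. Then
$$H\big((\phi^1+\phi^2)_t\,|\,\phi^1_r\big)\geq\alpha\,H\big(\phi^1_t,\phi^2_t\,|\,\phi^1_r\big).$$
\end{lem}

\begin{proof}
Let $m=2N$. For disjoint sets of indices $A,B$, not both empty, let $P(A,B)$ consist of the differences within $A$, the differences within $B$ and the sums between $A$ and $B$, all at scale $\delta^t$, together with $\phi^i_r$ for $i\in A\cup B$. Let $G_{a,b}=G_{b,a}$ be the average of $H(\phi^1_t,\phi^2_t)-H(P(A,B))$ over $\#A=a$, $\#B=b$.

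Take distinct $i,i'\notin A\cup B$. The variables $P(A\cup\{i\},B)$ and $P(A\cup\{i'\},B)$ each determine $P(A,B)$, and together they determine $P(A\cup\{i,i'\},B)$. The variables $P(A\cup\{i\},B)$ and $P(A,B\cup\{i\})$ together determine two of the $\phi^k_t$. By submodularity, $G_{a,b}$ is nonincreasing and convex in $a$, and
$$G_{a,b}\geq G_{a+1,b}+G_{a,b+1}.$$
Put $b_k=G_{k,k+1}$, $x_k=G_{k-1,k}-G_{k,k}$ and $z_k=G_{0,k}-G_{1,k}$. Then
$$b_{k-1}-b_k\leq2x_k,\qquad 0\leq x_k\leq z_k,$$
$$z_k\geq G_{0,k+1}\geq b_k+z_{k+1}+(k-1)x_{k+1}.$$

Let $\mu_k=\int_0^1v(1-v)^{k-1}e^v\,dv$ and $\lambda_k=\int_0^1v^2(1-v)^{k-1}e^v\,dv$. Then $\mu_1=1$, $\mu_{k+1}=\mu_k-\lambda_k$, and $\lambda_k$ is decreasing. Integration by parts gives $\lambda_1+2\mu_1=e$ and $\lambda_k+2\mu_k=(k-1)\lambda_{k-1}$ for $k\geq2$. Define
$$\Psi_1=ez_1-b_0,\qquad\Psi_k=\lambda_{k-1}\big(z_k+(k-2)x_k\big)-\mu_kb_{k-1}\quad(k\geq2).$$
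For $1\leq k<N$ we get
$$\Psi_k\geq\lambda_kz_k+\mu_k(2x_k-b_{k-1})\geq\lambda_kz_k-\mu_kb_k\geq\Psi_{k+1}.$$
Also $\Psi_N\geq-\mu_Nb_0$. Hence $ez_1\geq(1-\mu_N)b_0$. Since $z_1$ and $b_0$ are the two entropies in the conclusion and $\mu_N\to0$, we are done.
\end{proof}

\section{Dimension of pinned distance sets}\label{setup}

\subsection{Reduction to one scale}
Throughout this section we assume
\begin{equation}\label{assume}
\begin{gathered}
1<s_E<\dH(E),\qquad0<\kappa_0<1-\tau,\\
1<s_F<\dH\{x:\dH(\Delta_x(E))<\tau\}.
\end{gathered}
\end{equation}
For a random pin $X$ and a random point $Y$, let $(D,\theta)$ be the polar coordinates of $Y-X$. For $0\leq t\leq1$ put
$$f(t)=H(Y_t)-t,\qquad g(t)=H(X_t)-t,\qquad\kappa(t)=t-H(D_t|X_1).$$

\begin{lem}\label{reduce}
There are random points $X,Y\in\delta\Z^2$, lying in two fixed discs that are small compared with their separation, such that for $0\leq t\leq1$,
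\begin{gather}
f(t)\geq(s_E-1)t,\qquad g(t)\geq(s_F-1)t,\label{frost}\\
I(X;Y)=0,\qquad H(\theta_t|X)=H(\theta_t|Y)=t,\label{generic}\\
\kappa(1)-\kappa(t)\geq\kappa_0(1-t).\label{growth}
\end{gather}
\end{lem}

\begin{proof}
The exceptional set is Borel, since the Hausdorff content of $\Delta_x(E)$ is upper semicontinuous in $x$. Choose Frostman measures $\mu_E$ on $E$ and $\mu_F$ on the exceptional set, with exponents $s_E,s_F$ and supported in two such discs.

Orponen's theorem \cite{Orp} applies to two Frostman measures with disjoint supports and exponents greater than $1$. It says that the radial projection of either one, from almost every point with respect to the other, is absolutely continuous. By Lebesgue's differentiation theorem, there are a constant $C$ and a set $\Omega$ of positive $\mu_F\times\mu_E$-measure such that, for $(x,y)\in\Omega$ and $h>0$,
$$\mu_E\{y':|\theta(x,y')-\theta(x,y)|\leq h\}\leq Ch,$$
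$$\mu_F\{x':|\theta(x',y)-\theta(x,y)|\leq h\}\leq Ch.$$

The image of $\mu_E$ under $y\mapsto|x-y|$ has lower local dimension less than $\tau$ almost everywhere. So almost every $(x,y)\in\Omega$ satisfies
$$\mu_E\{y':\big||x-y'|-|x-y|\big|\leq2^{-n}\}\geq2^{-n\tau}$$
for infinitely many $n$. By Borel--Cantelli, there are infinitely many $n$ for which the set of such pairs has measure at least $n^{-2}$. Put $\delta=2^{-n}$, and let $(X,Y)$ have the law $\mu_F\times\mu_E$ conditioned on that set. Then \eqref{frost} and \eqref{generic} hold, with $X_1,Y_1$ in place of $X,Y$. Each value of $X_1$ allows only $O(\delta^{-\tau})$ values of $D_1$, so $\kappa(1)\geq1-\tau>\kappa_0$.

Let $t_0$ maximize $\kappa(t)-\kappa_0t$. Then $t_0>0$. By independence, $H(D_t|X_1)=H(D_t|X_{t_0})$ for $t\leq t_0$. Replace $\delta$ by $\delta^{t_0}$ and round $X,Y$ to the new grid. This preserves \eqref{frost} and \eqref{generic}, and gives \eqref{growth}.
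\end{proof}

\begin{lem}\label{box}
For $0\leq s\leq r\leq1$,
$$H(Y_s,\theta_r|X)\geq r+\min_{[s,r]}f,\qquad H(X_s,\theta_r|Y)\geq r+\min_{[s,r]}g.$$
\end{lem}

\begin{proof}
Condition on the cell $Y_s$ and dilate it to unit size. Apply \eqref{hl2}, at resolution $r-s$, to the point $Y$ and the line through $X$ and $Y$. The direction has full entropy by \eqref{generic}, so their mutual information is at least $r-s-f(s)+\min_{[s,r]}f$. The line is determined by $(X,\theta_r)$, and $I(X;Y|Y_s)=0$. So this mutual information is at most $H(\theta_r|X,Y_s)$. Now add $H(Y_s|X)=s+f(s)$. The second inequality is symmetric.
\end{proof}

\subsection{Bisectors of short chords}
Fix $0<\alpha<\frac1e$ and $0<\eta<s_E-1$, and put $\beta=1-\alpha$. In the end we let $\alpha\to\frac1e$ and $\eta\to0$.

The function $c(t)=H(Y_t|X,D_1)$ describes how $Y$ is distributed on a circle around $X$. It is nondecreasing and $1$-Lipschitz. Also $c(t)\leq H(Y_t|X,D_t)=f(t)+\kappa(t)$, with equality at $t=1$. Let $j$ be the largest number with $c(j)=c(1)-\eta$, and set
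$$u=f(1)-\eta,\qquad\rho=\delta^j,\qquad W=1-j,\qquad w=1-2j.$$
Then
\begin{equation}\label{cj}
0<u+\kappa(1)=c(j)\leq j<1.
\end{equation}
Since $f\geq0$ and $f(t)\geq c(t)-\kappa(1)$, we also have
\begin{equation}\label{flow}
f(t)\geq\min\{u,\ (t-j+u)_+\}.
\end{equation}

Take $m$ from Lemma \ref{tardos}. Let $Y^1,\dots,Y^m$ be copies of $Y$ that are conditionally independent given $(X,D_1,Y_j)$, and let $\theta^i$ be their polar angles about $X$.

We may refine so that, for all $i<k$, the triples $(X,Y^i,Y^k)$ have the same entropies, including those involving their distances, angles and bisectors. Indeed, the triples have a common law. The sorting that makes them uniform colours them with a number of colours that may grow as slowly as we wish. By Ramsey's theorem and exchangeability, all $\binom m2$ triples have the same colour with probability $\delta^{o(1)}$, and we keep the most likely common colour.

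For $i\neq k$,
\begin{equation}\label{branch}
H(Y^k_t|X,Y^i)=c(t)-c(j)>0\qquad(j<t\leq1).
\end{equation}
Hence $|Y^i-Y^k|=\delta^{j+o(1)}$. Let $\ell$ be the perpendicular bisector of $Y^1,Y^2$. It passes within $\delta^{W-o(1)}$ of $X$, and its angle is $\frac12(\theta^1+\theta^2)$ up to the same error. So Lemma \ref{tardos} gives, for $j\leq r\leq t\leq W$ and $0\leq s\leq1$,
\begin{equation}\label{T}
H(\ell_t|X,D_s,\theta^1_r)\geq\alpha\,H(\theta^1_t,\theta^2_t|X,D_s,\theta^1_r).
\end{equation}
Given $X$, the variables $\ell_j$ and $\theta^1_j$ determine each other. By \eqref{generic} and \eqref{T}, the nondecreasing function $d(t)=t-H(\ell_t|X)$ satisfies
\begin{equation}\label{def}
d(t)\leq\beta(t-j)_+\qquad(0\leq t\leq W).
\end{equation}

Next we show that $\ell$ meets too many pins, even after localizing $X$.

\begin{lem}\label{excess}
For $0\leq r<W$ we have $I(X;Y^1,Y^2|X_r)\leq(1-\kappa_0)(W-r)$.
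\end{lem}

\begin{proof}
Since $I(X;Y^1)=0$, the left side equals
$$H(Y^2|Y^1,X_r)-H(Y|X,D_1,Y_j).$$
Let $x_0$ be the centre of $X_r$ and let $D^0=|Y-x_0|$. The function $y\mapsto|y-X|-|y-x_0|$ varies by $O(\delta^{r+j})$ on the cell $Y_j$. So $(Y^1,X_r)$ determines $|Y^2-x_0|$ at scale $\delta^{r+j}$. For the same reason, $D^0_{r+j}$ and $D_{r+j}$ determine each other given $(X,Y_j)$. Using independence,
$$H(Y^2|Y^1,X_r)\leq H(Y|X_r,Y_j,D^0_{r+j})=H(Y|X,Y_j,D_{r+j}).$$
The left side in the lemma is therefore at most $H(D_1|X,D_{r+j})$, and \eqref{growth} applies.
\end{proof}

\begin{lem}\label{chain}
We have $j<\frac12$, and
\begin{align}
H(X_W|X_r,\ell_W)&\leq\beta(w-r)_+\qquad(0\leq r<W),\label{ch1}\\
H(X_W|\ell_W)&\leq\max\{d(W),\ \beta(w-j)\}.\label{ch2}
\end{align}
\end{lem}

\begin{proof}
Put $\mathcal E(r)=W-r-I(X_W;\ell_W|X_r)$, so that
$$H(X_W|X_r,\ell_W)=g(W)-g(r)+\mathcal E(r).$$
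By Lemma \ref{excess}, $\mathcal E(r)>0$ for $r<W$. Apply \eqref{hl2} to $X$ and $\ell$ inside the cell $X_r$. For every $r<W$, this gives $r'\in(r,W]$ with
\begin{equation}\label{link}
g(r')-g(r)+\mathcal E(r)\leq d(r'-r).
\end{equation}

By \eqref{def} and \eqref{link}, there is a largest $t\in(r,W]$ with $g(t)-g(r)+\mathcal E(r)\leq\beta(t-r-j)_+$. If $t<W$, then \eqref{link} at $t$ gives a larger one, because $(\cdot-j)_+$ is superadditive. This proves \eqref{ch1}. At $r=0$ its left side is positive, so $w>0$.

Now let $t$ be the largest number with $g(t)+\mathcal E(0)\leq d(t)$. Then $d(t)>0$, so $t>j$. If $t=W$, we have \eqref{ch2}. Otherwise apply \eqref{link} at $t$ to get $t'>t$. By maximality of $t$ we have $d(t'-t)>0$, so $t'-t>j$. Hence $g(t')+\mathcal E(0)\leq\beta(t'-2j)$. Further applications of \eqref{link} preserve this inequality, so the largest point where it holds is $W$. Since $W-2j=w-j$, we are done.
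\end{proof}

\subsection{The pins at the finest scales}
If the circles branch at many of the first $j$ scales, then the pins can branch only a little at the last $j$ scales. This is a local weighted $L^2$ estimate, close in spirit to the ball inflation in \cite{GLW}.

\begin{lem}\label{fine}
We have $g(W)\geq g(1)+2c(j)-j$.
\end{lem}

\begin{proof}
Let $b=H(X|X_W)=j+g(1)-g(W)$. We must show $b/2\leq j-c(j)$. Let $x_0$ be the centre of a typical cell $X_W$, and write $X=x_0+\delta^Wv$. Then $v$ ranges over a bounded $\rho$-separated set $B$ with $\#B=\delta^{-b+o(1)}$. Let $\lambda$ be the uniform probability measure on $B$, and fix a small $\epsilon>0$.

\emph{Step 1.} We find a bad set of directions, made of at most $\delta^{\epsilon-o(1)}\rho^{-1}$ arcs of length $\rho$, with the following property. If the unit vectors $\omega_P$ avoid it, with $O(1)$ of them in each arc of length $\rho$, then
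\begin{equation}\label{sieve}
\int\Big|\sum_Pa_Pe^{2\pi iR\,\omega_P\cdot v}\Big|^2d\lambda(v)\leq\delta^{-j+b/2-2\epsilon-o(1)}\sum_P|a_P|^2
\end{equation}
whenever $\delta^\epsilon\rho^{-1}\leq|R|\leq\rho^{-1}$.

We need the norm of the matrix $\widehat\lambda(R(\omega_P-\omega_{P'}))$. The entries with $|\omega_P-\omega_{P'}|\lesssim\rho$ contribute $O(1)$, which is acceptable as $b\leq2j$. Group the other entries by the dyadic size $h$ of $|\omega_P-\omega_{P'}|$. Then partition the circle into arcs $J$ of length $h$, and form blocks according to the arc containing $\omega_P$. For fixed $h$, each row and column meets $O(1)$ blocks, so it suffices to bound the Hilbert--Schmidt norm of each block.

Let $\mathcal Q(J)$ be the set of unit squares containing some $R(\omega-\omega')$ with $R$ in the above range, $\omega\in J$ and $|\omega-\omega'|\approx h$. Such a square fixes the midpoint of the chord $\omega\omega'$ up to $O(\delta^{-\epsilon}\rho/h)$. For given $R$, it also fixes the length of the chord up to $O(\delta^{-\epsilon}\rho)$. Thus a square belongs to $\mathcal Q(J)$ for $\lesssim\delta^{-\epsilon}\max\{1,\rho h^{-2}\}$ arcs $J$, and the squared Hilbert--Schmidt norm of the block of $J$ is
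$$\lesssim\delta^{-2\epsilon}\min\{h^{-1},h\rho^{-1}\}\sum_{Q\in\mathcal Q(J)}\sup_Q|\widehat\lambda|^2.$$
Since $B$ is bounded and $\rho$-separated, the sum of $\sup_Q|\widehat\lambda|^2$ over all $Q$ within $O(\rho^{-1})$ of the origin is $\lesssim\rho^{-2}/\#B$, by Plancherel. So the displayed quantity has average $\lesssim\delta^{-3\epsilon}\rho^{-2}/\#B$ over $J$. Declare $J$ bad if it exceeds $\delta^{-4\epsilon}\rho^{-2}/\#B$. This gives \eqref{sieve}.

\emph{Step 2.} Let $P=Y_j$, let $\omega_P$ point from $x_0$ to the centre of $P$, and let $D^0=|Y-x_0|$. As $j<\frac12$,
$$D=D^0-\delta^W\omega_P\cdot v+O(\delta).$$
By \eqref{generic}, we may discard the event that $\omega_P$ is bad. Fix also a typical value of $D_j$. Then each arc of length $\rho$ contains $O(1)$ of the $\omega_P$.

Put $a=H(D_1|X,D_j)$. By independence,
$$H(P,D^0_1|X_W,D_j)=H(P,D_1|X,D_j)=a+c(j).$$
So the set $A$ of values of $(P,D^0_1)$ has $\delta^{-a-c(j)+o(1)}$ elements, and the values of $(P,D^0_1,v)$ fill a proportion $\delta^{o(1)}$ of $A\times B$.

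Let $S_v$ be the union of the cells $D_1$ that occur with $v$. After discarding atypical values, $|S_v|\leq\delta^{1-a-o(1)}$. By \eqref{growth}, we may also assume that $S_v$ has density at most $\delta^{\kappa_0\epsilon-o(1)}$ in every interval of length $\delta^{1-\epsilon}$.

Take a Schwartz function $\psi\geq0$ that is positive on a large interval around $0$ and has $\widehat\psi$ supported in $[-1,1]$. Identifying cells with their centres, put
$$F_v(t)=\frac1{\delta\,\#A}\sum_{(P,t_0)\in A}\psi\Big(\frac{t-t_0+\delta^W\omega_P\cdot v}\delta\Big).$$
Then $\|F_v\|_1\lesssim1$ and $\int\!\int_{S_v}F_v\,dt\,d\lambda\geq\delta^{o(1)}$. By the density bound, a smooth cutoff of $F_v$ to frequencies $\lesssim\delta^{\epsilon-1}$ contributes only $\delta^{\kappa_0\epsilon-o(1)}$ to this integral. To the remainder $F_v^{\rm high}$ apply Cauchy--Schwarz, Plancherel and \eqref{sieve}:
$$\delta^{a-1+o(1)}\leq\int\|F_v^{\rm high}\|_2^2\,d\lambda(v)\leq\delta^{-j+b/2-2\epsilon-o(1)}\,\frac1{\delta\,\#A}.$$
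Hence $b/2\leq j-c(j)+2\epsilon$. Let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We keep the assumptions and notation of Section \ref{setup}, and put
$$k=g(W)+\kappa_0W,\qquad\gamma=\frac\alpha{2+\alpha}.$$
Lemmas \ref{excess} and \ref{chain} give $k\leq\beta w$. The main step improves this bound.

\begin{prop}\label{key}
We have $k\leq\beta w-\gamma\big(\min\{u,\alpha w\}-2\alpha(j-u)\big)$.
\end{prop}

\begin{proof}
Let $k'=H(X_W|\ell_W)$ and $p(s)=H(X_s|Y^1,Y^2)$. By Lemma \ref{excess},
\begin{equation}\label{kk}
k\leq p(W)\leq k',\qquad I(X;Y^1,Y^2)-I(X;\ell_W)\leq k'-k.
\end{equation}
If $k'\leq\beta(w-j)$ we are done, since $\beta j\geq\gamma u$. So by \eqref{ch2} we may assume $k'\leq d(W)$, that is,
\begin{equation}\label{sigma}
\sigma:=H(\ell_W|X)-j\leq w-k'.
\end{equation}
Put $N(s)=H(\theta^1_{j+s}|X,\ell_W)$. Then \eqref{T}, with $r=j$, $t=W$ and $s=0$, says that
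\begin{equation}\label{Tpair}
\sigma+N(w)\leq\sigma/\alpha.
\end{equation}
We shall bound $N(w)$ from below by a projection argument.

\emph{The projection.} Let $r$ be the largest number with $p(r)=0$, and put $w'=w-r$. By \eqref{ch1} and \eqref{kk}, we have $p(w)=p(W)>0$, so $w'>0$, and
\begin{equation}\label{pins}
p(r+s)\geq k-\beta(w'-s)\qquad(0\leq s\leq w').
\end{equation}
Choose coordinates depending only on $(\ell_W,X_r)$. The first axis is the central line of the cell $\ell_W$, and the origin is within $O(\delta^r)$ of $X$. Let $\xi$ be the first coordinate of $X$, and write $Y^1=(y_1,y_2)$. Then $|y_2|=\delta^{j+o(1)}$. Set
$$z_1=\rho/y_2,\qquad z_2=\rho y_1/y_2.$$
The angle $\phi$ between the line $XY^1$ and the axis has size $\delta^{j+o(1)}$, and
\begin{equation}\label{cot}
\rho\cot\phi=z_2-\xi z_1+O(\delta^{w-o(1)}).
\end{equation}

Let $V=(\ell_W,X_r,(z_2)_r)$, and let $z_2^0$ be the centre of $(z_2)_r$. Define
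$$Z=\big(z_1,\ \delta^{-r}(z_2-z_2^0)\big),$$
and let $L$ be the line through $Z$ with slope $\delta^{-r}\xi$. Since $p(r)=0$, both $V$ and $Z$ are determined by $(Y^1,Y^2)$. Therefore
$$H(L_s|Z_{w'},V)\geq p(r+s)>0\qquad(0<s\leq w').$$
For $\beta\leq t\leq1$, Lemma \ref{furst} and \eqref{pins} give
\begin{equation}\label{proj}
I(Z_{w'};L_{w'}|V)\geq\min_{0\leq s\leq w'}\big(H(Z_s|V)+t(w'-s)\big)-\frac{tw'-k}2.
\end{equation}

\emph{The left side of \eqref{proj}.} Given $(X,\ell_W)$, the variables $(z_2)_r$ and $\theta^1_{j+r}$ determine each other, by \eqref{cot}. Also $(X,V,\theta^1_W)$ determines $L_{w'}$. With \eqref{kk} we get
\begin{equation}\label{left}
\begin{aligned}
I(Z_{w'};L_{w'}|V)&\leq I(Z_{w'};X|V)+H(L_{w'}|X,V)\\
&\leq k'-k+N(w)-N(r).
\end{aligned}
\end{equation}

\emph{The right side of \eqref{proj}.} Fix $s$ and put $r'=j+r+s$, so that $W-r'=w'-s$. Given $(X,V)$, the cell $Z_s$ determines $y_1=z_2/z_1$ at scale $\delta^s$, and $z_2-\xi z_1$ at scale $\delta^{r+s}$. So it determines $D_s$ and $\theta^1_{r'}$. Hence
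\begin{align*}
H(Z_s|V)+N(r)&\geq H(D_s,\theta^1_{r'}|X,\ell_W)\\
&=H(D_s,\theta_{r'}|X)+H(\ell_W|X,D_s,\theta^1_{r'})-\sigma-j\\
&\geq\beta H(D_s,\theta_{r'}|X)+\alpha H(D_s,\theta_W|X)-\sigma-j\\
&\geq w-\sigma-\beta(w'-s)+\min_{[s,W]}f.
\end{align*}
The third line uses \eqref{T}. The fourth uses Lemma \ref{box}, since $(X,D_s,\theta_s)$ determines $Y_s$.

Choose $t=\beta+u'/w'$, where $u'=\min\{u,\alpha w'\}$. By \eqref{flow},
$$\min_{[s,W]}f-\frac{u's}{w'}\geq-\alpha(j-u).$$
Indeed, for $s\geq j$ the left side is nonnegative, and for $s\leq j$ it is at least $(s-j+u)_+-\alpha s$. So the minimum in \eqref{proj} is at least
$$w-\sigma+u'-\alpha(j-u)-N(r).$$

\emph{Conclusion.} Combining this with \eqref{proj} and \eqref{left},
$$\sigma+N(w)+k'-k\geq w+\frac{k+u'-\beta w'}2-\alpha(j-u).$$
By \eqref{sigma} and \eqref{Tpair}, the left side is at most $(w-k)/\alpha$. Since $w'\leq w$ and $\alpha<\beta$, we have $u'-\beta w'\geq\min\{u,\alpha w\}-\beta w$. Rearranging gives
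$$\Big(\frac1\alpha+\frac12\Big)(\beta w-k)\geq\frac12\min\{u,\alpha w\}-\alpha(j-u),$$
which is the proposition.
\end{proof}

We now prove Theorem \ref{main}. By countable stability of dimension, we may assume $\tau<1$. Suppose that the exceptional set has dimension greater than $1$, and choose parameters as in \eqref{assume}. Lemma \ref{fine}, \eqref{frost} and $W>\frac12$ give
$$k\geq s_F-1+2c(j)-j+\frac{\kappa_0}2.$$
By Proposition \ref{key},
$$s_F-1\leq\beta(1-2j)+j-2c(j)-\frac{\kappa_0}2-\gamma\min\{u,\alpha(1-2j)\}+2\alpha\gamma(j-u).$$
Since $\alpha<\frac1e$, we have $2\beta-1>0.26>4\alpha\gamma$. So, with the number $c(j)$ held fixed, the right side decreases in $j$. By \eqref{cj} we may replace $j$ by $c(j)=u+\kappa(1)$. Using $1+2\beta-4\alpha\gamma>2$ and $\kappa(1)\geq\kappa_0$, we obtain
$$s_F-1\leq\beta-(1+2\beta)u-\gamma\min\{u,\alpha(1-2u)\}-\tfrac52\kappa_0.$$
The right side decreases in $u$, and $u\geq s_E-1-\eta$. Let $\eta\to0$, $\alpha\to\frac1e$, $s_E\to s$ and $\kappa_0\to1-\tau$. This gives $s_F\leq\Phi(s)-\frac52(1-\tau)$, which proves the first assertion.

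Finally, $\Phi$ is decreasing and $\Phi(s_0)=s_0$. For $s\leq s_0$ we have $\Phi(s)-s\leq3.42\,(s_0-s)$. So the exceptional set has dimension less than $s$ if $s>s_0$ and $\tau=1$, and also if $s\leq s_0$ and $\tau<1-\frac{11}8(s_0-s)$. In either case it cannot contain $E$. \qed

\section{Proof of Theorem \ref{second}}

Assume \eqref{assume} for some $\tau<1$, and keep the notation of Section \ref{setup}. It suffices to show that $s_F\leq\frac74-\frac1{2e}$.

\subsection{A scale with few bisectors}
Let $\ex(r)=r-I(X_r;\ell_r)$ and $A=\max_{[0,W]}\ex$. Lemma \ref{excess} gives $A\geq\kappa_0/2$. By \eqref{hl1} and \eqref{frost}, there is $t\leq W$ with
\begin{equation}\label{few}
H(\ell_t)\leq2t-(s_F-1)t-2A.
\end{equation}
Since $H(\ell_t)\geq2t-d(t)-A$, we get $d(t)\geq(s_F-1)t+A$. In particular $t>j$ and $t\geq\kappa_0/2$. Put
$$n=t-j,\qquad B=\max_{[0,t]}\ex\leq A.$$
Apply Lemma \ref{furst} to $X$ and $\ell$, with exponent $s_F$. By \eqref{frost} and \eqref{def},
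\begin{equation}\label{B}
2B\leq\max_{0\leq s\leq t}\big(\beta(s-j)_+-(s_F-1)s\big)=\beta n-(s_F-1)t.
\end{equation}

Let $T=\ell_j$. By \eqref{hl2} we have $\ex(j)\leq0$, so $H(T)=2j$. We shall prove the following lower bound.

\begin{prop}\label{many}
We have $2H(\ell_t|T)\geq3n-2j-3A-5B-3\eta$.
\end{prop}

Together with \eqref{few} and \eqref{B}, this gives
$$2(s_F-1)t\leq n+2j+4B+3\eta\leq(1+2\beta)n+2j-2(s_F-1)t+3\eta.$$
As $2\beta>1$, we conclude that $4(s_F-1)\leq1+2\beta+6\eta/\kappa_0$. Letting $\eta\to0$ and $\alpha\to\frac1e$ proves Theorem \ref{second}.

\subsection{Proof of Proposition \ref{many}}
Forget the points $Y^3,\dots,Y^m$. Let $(X',Y^3)$ be a copy of $(X,Y^2)$, conditionally independent of it given $(Y^1,T)$. Let $\ell'$ be the bisector of $Y^1,Y^3$. \emph{All entropies in this proof are conditioned on $T$}, unless stated otherwise.

Use the central line of $T$ as the first axis, and write $\tilde p=(p_1,p_2/\rho)$ for a point $p$. For distinct $i,k\in\{1,2,3\}$, write
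$$Y^k-Y^i=(\rho^2a_{ik},\rho b_{ik}),\qquad U^{ik}=(a_{ik},b_{ik}),\qquad Z^{ik}=\frac{U^{ik}}{b_{ik}^2+\rho^2a_{ik}^2}.$$
The vectors $U^{ik}$ are bounded. The point $Z^{ik}$ is a rescaled inversion of $Y^k$ about $Y^i$, and
\begin{equation}\label{dual}
|Y^k-p|=|Y^i-p|\iff2(\tilde p-\tilde Y^i)\cdot Z^{ik}=1.
\end{equation}

\emph{Step 1: nondegeneracy.} By \eqref{branch} and conditional independence,
\begin{equation}\label{spread}
H(U^{13}_s|X',Y^1,Y^2)>0\qquad(0<s\leq w).
\end{equation}
Given $(X',Y^1)$, the point $Y^3$ lies within $O(\delta)$ of a known circle. So either of $(b_{13})_s$ and $(a_{13}/b_{13})_s$ determines $U^{13}_s$. By \eqref{spread}, it follows that $|b_{23}|$ and $|a_{12}/b_{12}-a_{13}/b_{13}|$ are $\delta^{o(1)}$, as are $|b_{12}|$ and $|b_{13}|$.

Consequently $U^{ik}_s$ and $Z^{ik}_s$ determine each other. Also, the rescaled lines $\tilde\ell,\tilde\ell'$ meet at an angle $\delta^{o(1)}$. Their intersection $O$ is the rescaled circumcentre of $Y^1,Y^2,Y^3$, and $|O|\leq\delta^{-o(1)}$. Given $Y^i$, \eqref{dual} identifies $O$ with a line through the two points $Z^{ik}$, with distortion $\delta^{-o(1)}$.

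We claim that
\begin{equation}\label{twoends}
H(O_s|Y^1,Y^2)>0,\qquad H(O_s|Y^1,Y^3)>0\qquad(0<s\leq w).
\end{equation}
Suppose that the first entropy vanishes. The point $Z^{13}$ lies on the line corresponding to $O$, and within $\delta^{w-o(1)}$ of the line corresponding to $\tilde X'$. If $|O-\tilde X'|=\delta^{s'+o(1)}$ with $s'<s$, these two lines locate $Z^{13}$ at scale $\delta^{s-s'}$. This contradicts \eqref{spread}. So $X'_s$ is determined by $(Y^1,Y^2,T)$, and then by $(Y^1,T)$, by conditional independence. But the second inequality of Lemma \ref{box}, with $r=\max\{s,j\}$, shows that $X_s$ is not determined by $(Y,\theta_j)$. This proves the first half of \eqref{twoends}, and the second is symmetric.

\emph{Step 2: entropy of the chords.} The variables $(Y^1,T,U^{12}_s)$ determine $\ell_{j+s}$, and $T$ has at most $\delta^{-j-o(1)}$ values given $Y^1$. Without conditioning on $T$, independence gives $H(\ell_{j+s}|Y^1)\geq I(X;\ell_{j+s})$. The same applies to the other chords $U^{21}$ and $U^{13}$. Hence
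\begin{equation}\label{chord}
H(U^{ik}_s|Y^i)\geq s-\ex(j+s)\qquad(ik=12,21,13;\ \ 0\leq s\leq w).
\end{equation}

Next,
\begin{equation}\label{upper}
H(Y^3|Y^2,U^{23}_s)\leq w-s+\eta\qquad(0\leq s\leq w).
\end{equation}
Indeed, the conditioning locates $Y^3$ in a $\delta^{2j+s}\times\delta^{j+s}$ box. Since $T$ is determined by $(X',Y^3_j)$ and $X'$ is independent of $Y^3$, the entropy of $Y^3$ given this box does not change if we also condition on $X'$. The box then determines $|Y^3-X'|$ at scale $\delta^{2j+s}$. Specifying this distance at scale $\delta$ costs at most $w-s$, and the remaining entropy is at most $c(1)-c(j)=\eta$.

Put
$$v=I(Y^1;Y^3|Y^2)=H(Y^3|Y^2)-H(Y^3|Y^1).$$
By \eqref{chord} with $s=w$, we have $H(Y^3|Y^2)\geq w-A+v$. So \eqref{upper} gives
\begin{equation}\label{third}
H(U^{23}_s|Y^2)\geq s-(A+\eta-v).
\end{equation}
Taking $s=0$ shows that $v\leq A+\eta$.

\emph{Step 3: entropy of the circumcentre.} Let $h_i=n-H(O_n|Y^1,Y^i)$ for $i=2,3$. Given $Y^1$, apply Lemma \ref{furst} with exponent $1$ to the point $Z^{12}$ and the line corresponding to $O$. By \eqref{twoends} and \eqref{chord},
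$$n-B-\tfrac12h_2\leq I(Y^2;O_n|Y^1)\leq H(O_n|Y^1,Y^3)=n-h_3.$$
The second inequality holds because $I(Y^2;Y^3|Y^1)=0$. The same bound holds with $2$ and $3$ exchanged, so $h_2\leq2B$.

Now condition on $Y^2$ instead, and apply the lemma to the point $Z^{21}$. This gives $I(Y^1;O_n|Y^2)\geq n-2B$. Therefore
\begin{equation}\label{q}
q:=H(O_n|Y^2,Y^3)\geq n-2B-v.
\end{equation}

\emph{Step 4: the Kakeya set.} Since the circumcentre lies on the bisector of $Y^2,Y^3$, there is $|\zeta|\leq\delta^{-o(1)}$ with
\begin{equation}\label{ES}
O=\tilde Y^2+\tfrac12(\rho^2a_{23},\,b_{23})+\zeta\,(-b_{23},\,a_{23}).
\end{equation}
Put $G=(O,\zeta)$. Letting $\zeta$ vary in \eqref{ES} defines a segment $\Lambda\ni G$ in $\R^3$, which depends only on $(Y^2,Y^3)$. By the inscribed angle theorem, $|\zeta|=\frac\rho2|\cot\psi|$, where $\psi=\delta^{j+o(1)}$ is the angle between $\ell$ and $\ell'$. So $(\ell_t,\ell'_t)$ determines $G_n$.

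We check the hypothesis of Lemma \ref{kakeya} at resolution $n$. Let $\Pi\supset\Lambda$ be a random $(t_1,t_2)$-prism. It determines $\Lambda_{t_2}$, and hence $\tilde Y^2_{t_2}$. Given $X$, this determines $\theta^2_{j+t_2}$. By \eqref{generic}, $I(Y^2;\Pi)\geq t_2$.

The prism lies within $\delta^{t_1-o(1)}$ of a plane, with unit normal $(\nu_1,\nu_2,\nu_3)$ say. If $t_1>0$, then $|(\nu_1,\nu_2)|=\delta^{o(1)}$. By \eqref{ES}, $(Y^2,\Pi)$ determines the two numbers
$$\nu_1\rho^2a_{23}+\nu_2b_{23},\qquad\nu_2a_{23}-\nu_1b_{23}$$
at scale $\delta^{t_1}$. This linear system has determinant of size $\nu_1^2\rho^2+\nu_2^2\geq\delta^{2j+o(1)}$. So $(Y^2,\Pi)$ determines $U^{23}_{(t_1-2j)_+}$. By \eqref{third},
$$H(\Pi)=I(Y^2;\Pi)+H(\Pi|Y^2)\geq t_1+t_2-\omega,\qquad\omega=2j+A+\eta-v.$$
Lemma \ref{kakeya} now gives $H(G_n)\geq3q-\omega$.

Finally, $(Y^2,\ell_t)$ determines $U^{21}_n$ by reflection, and $H(G_n|Y^2,Y^3)=q$. Using \eqref{chord} and \eqref{q},
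\begin{align*}
2H(\ell_t)\geq H(\ell_t,\ell'_t)&\geq H(G_n)+H(U^{21}_n|G_n,Y^2,Y^3)\\
&\geq(3q-\omega)+(n-B-v-q)\\
&\geq3n-2j-5B-A-2v-\eta.
\end{align*}
Since $v\leq A+\eta$, the proposition follows. \qed

\end{document}
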